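\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\tr}{tr}

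\begin{document}

\title[Harmonic maps from $\RCD(K,\infty)$ to $\CAT(\kappa)$ spaces]{Dimension-free Lipschitz estimates and Bochner inequality for harmonic maps from $\RCD(K,\infty)$ spaces to $\CAT(\kappa)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that harmonic maps from $\RCD(K,\infty)$ spaces into $\CAT(0)$ spaces, or into balls of radius less than $\pi/(2\sqrt\kappa)$ in $\CAT(\kappa)$ spaces, are locally Lipschitz. The source need not be finite dimensional, doubling or locally compact. Apart from $K$, it enters the Lipschitz estimate only through the square root of the logarithm of one volume ratio. On $\RCD(K,N)$ spaces this gives the optimal order $\sqrt N/R+\sqrt{K^-}$. We also prove the Bochner--Eells--Sampson inequality, with a Hessian-type term, for the full energy density.\\
The proofs compare a harmonic map with its iterated heat kernel barycenters in the Euclidean cone over the target.
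\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to remove the upper bound on the dimension from the interior regularity theory of harmonic maps between singular spaces.

\medskip

Let $u$ be a smooth harmonic map from a manifold with Ricci curvature at least $K$ to a manifold with sectional curvature at most $\kappa\ge0$. The formula of Eells--Sampson \cite{ES} yields
\begin{equation}\label{eq:BES}
\Delta\frac{|\di u|^2}{2}\ge\big|\nabla|\di u|\big|^2+K|\di u|^2-\kappa|\di u|^4 ,
\end{equation}
where $|\di u|$ is the Hilbert--Schmidt norm. The dimension does not appear in \eqref{eq:BES}. It enters the gradient estimates of Cheng \cite{Cheng} and Choi \cite{Choi} afterwards, through the Laplacian comparison theorem.

For singular targets and smooth sources, Lipschitz regularity goes back to Gromov--Schoen \cite{GS}, Korevaar--Schoen \cite{KS} and, for $\kappa>0$, Serbinowski \cite{Serb}; see also \cite{ZZZ}. Zhang--Zhu \cite{ZZ} treated Alexandrov sources. Mondino--Semola \cite{MS} and Gigli \cite{Gigli23} proved independently that harmonic maps from $\RCD(K,N)$ spaces to $\CAT(0)$ spaces are locally Lipschitz. Recently Gennaioli \cite{Gen}, building on \cite{GGZZ}, extended this to maps into balls of radius less than $\pi/(2\sqrt\kappa)$ in $\CAT(\kappa)$ spaces, and Han--Zhang--Zhu \cite{HZZ} obtained a parabolic version for $\CAT(0)$ targets.

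All these theorems require $N<\infty$. Some of the tools in \cite{Gigli23} are developed on $\RCD(K,\infty)$ spaces, but the regularity proofs depend on rectifiability, on the Laplacian comparison and on Moser's iteration. None of these is available in a general $\RCD(K,\infty)$ space, a class which contains every separable Hilbert space with a non-degenerate Gaussian measure.

\smallskip

Our main result covers this class. Harmonic maps are local minimizers of $\int|\di u|^2\di\meas$. The definition, given in Section \ref{sub:energy}, agrees with the usual one when $N<\infty$. We write $K^-:=\max\{-K,0\}$.

\begin{theorem}\label{thm:main}
Let $(X,\dist,\meas)$ be an $\RCD(K,\infty)$ space, let $(Y,\dist_Y)$ be a complete $\CAT(\kappa)$ space with $\kappa\ge0$, and let $u:\Omega\to Y$ be harmonic on an open set $\Omega\subset X$. If $\kappa>0$, assume that $u$ takes values in a closed ball of radius less than $\pi/(2\sqrt\kappa)$. Then $u$ has a locally Lipschitz representative.

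Moreover, for all $\theta\in(0,1)$ and $\rho\in(0,\pi/2)$ there are $\eps=\eps(\theta)\in(0,1)$ and $C=C(\theta,\rho)$ with the following property. If $B_R=B_R(x_0)\subset\Omega$ and $u(B_R)\subset\overline B_D(o)$ with $\sqrt\kappa D\le\rho$, then
\begin{equation}\label{eq:main}
\big\||\di u|\big\|_{L^\infty(B_{\theta R})}+\Lip\big(u|_{B_{\theta R}}\big)\le CD\left(\frac1R\sqrt{1+\log\frac{\meas(B_R)}{\meas(B_{\eps R})}}+\sqrt{K^-}\right).
\end{equation}
\end{theorem}

In finite dimension, the constants in \cite{MS,Gigli23,GGZZ} are unspecified functions of $K$, $N$ and $R$. Theorem \ref{thm:main} determines their order. It also extends to maps between singular spaces the Liouville theorem of Brighton \cite{Brighton} for bounded harmonic functions on weighted manifolds.

\begin{corollary}\label{cor:main}
Let $u$ be as in Theorem \ref{thm:main}.
\begin{itemize}
\item[(i)] If $X$ is an $\RCD(K,N)$ space, the right-hand side of \eqref{eq:main} can be replaced by $C(\theta,\rho)\,D\big(\sqrt N/R+\sqrt{K^-}\big)$.
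\item[(ii)] Let $K=0$ and $\Omega=X$. If $\kappa>0$, or if $\kappa=0$ and $\sup_{B_R(x_0)}\dist_Y(u,o)=o(\sqrt R)$ as $R\to\infty$, then $u$ is constant.
\end{itemize}
\end{corollary}

These statements are optimal in three respects.
\begin{itemize}
\item The radius $\pi/(2\sqrt\kappa)$ cannot be allowed. For $n\ge7$ the discontinuous map $x\mapsto(x/|x|,0)$, from the unit ball of $\R^n$ to a closed hemisphere of $S^n$, is minimizing \cite{JK}.
\item The term $\sqrt N/R$, and hence the square root of the logarithm in \eqref{eq:main}, cannot be lowered. The harmonic extension of $\operatorname{sign}x_1$ to the unit ball of $\R^N$ has gradient $N\fint_{S^{N-1}}|x_1|\ge\sqrt{N/3}$ at the origin.
\item The term $\sqrt{K^-}$ is needed in Corollary \ref{cor:main}(i). To see this, let $R\to\infty$ for a bounded non-constant harmonic function on a rescaled hyperbolic plane.
\end{itemize}

Our second result is that \eqref{eq:BES} holds in the same generality.

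\begin{theorem}\label{thm:Bochner}
Let $u$ be as in Theorem \ref{thm:main}. Every point of $\Omega$ is the centre of a ball $B$ such that $|\di u|\in W^{1,2}(B)\cap L^\infty(B)$ and \eqref{eq:BES} holds in $B$ in the sense of distributions.
\end{theorem}

The Bochner inequalities of \cite{ZZZ,MS,Gigli23,GGZZ,Gen} concern $\lip u$, which is the operator norm of the differential. For the energy density, see Freidin \cite{Freidin} when the source is smooth; Gigli asked for such an inequality on $\RCD$ spaces in the introduction of \cite{Gigli23}. We do not construct the full Hessian $\nabla\di u$. We prove existence for the Dirichlet problem only when $\kappa=0$ (Proposition \ref{prop:exist}).

\subsection*{Strategy of the proof}

The proofs in \cite{ZZ,MS,Gigli23,Gen} regularize $\dist_Y(u(x),u(y))$ by a Hopf--Lax formula. We regularize the map itself. Let $T_tv(x)$ be the barycenter of the image under $v$ of the heat kernel $p_t(x,\cdot)$, and set $v_n:=(T_{s/n})^nu$. Such iterations were introduced by Jost \cite{Jost} and Sturm \cite{Sturm05}, and the latter used them to propagate Lipschitz bounds. We take barycenters in the cone over $Y$, which is $\CAT(0)$ when $Y$ is $\CAT(1)$.

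For $Y=\R^k$ we would have $v_n=P_su$ and $|\di v_n|\le e^{-Ks}P_s|\di u|$. A version of this bound survives for singular targets. We deduce it from Braun's estimate \cite{Braun} for the heat flow on $1$-forms.

The main point is that $v_n$ stays within $O(s^2)$ of $u$ as $n\to\infty$. As in \cite{ZZ,MS}, we combine a quadrilateral comparison with an asymptotic mean value inequality. Here, however, the errors are summed along the iteration, so they only need to be $o(t)$ in $L^1$, and no perturbation argument is required. The $L^1$ estimate comes from integrating the reverse Poincar\'e inequality in time, in the spirit of Ledoux \cite{Ledoux}. Positive curvature is absorbed by a variant of the convex function of Kendall \cite{Kendall} and Yokota \cite{Yokota}.

Since $u$ is minimizing and $v_n$ is close to it, the local energy of $u$ is at most that of $v_n$, up to $O(s^2)$. Letting $s\to0$ gives first the boundedness of $|\di u|$ and then \eqref{eq:BES}. Finally, \eqref{eq:BES} leads to an inequality of Keller--Osserman type, from which we derive \eqref{eq:main}. Throughout, Wang's Harnack inequality replaces Moser's iteration.

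\section{Preliminaries}

\subsection{Geometric Analysis tools on $\RCD(K,\infty)$ spaces}

From now on $(X,\dist,\meas)$ is an $\RCD(K,\infty)$ space \cite{AGS14,AGMR}, with $\meas$ of full support and finite on bounded sets. Integrals are taken with respect to $\meas$ unless otherwise indicated.

We write $A\Subset B$ if $A$ is bounded and at positive distance from $X\setminus B$; no compactness is implied. A \emph{cut-off function in $B$} is a Lipschitz function $X\to[0,1]$ with support $\Subset B$. For $B$ open and bounded, $w\in W^{1,2}(B)$ means that $\chi w\in W^{1,2}(X)$ for all such $\chi$ and that $w,|\nabla w|\in L^2(B)$. For $g\in L^1(B)$, we write $\Delta w\ge g$ in $B$ if
\[
-\int\nabla w\cdot\nabla\chi\ge\int g\chi\qquad\text{for every cut-off function $\chi$ in $B$.}
\]
We use this notation also when $w$ is the square of a function in $W^{1,2}(B)$. If $w\in W^{1,2}(B)$, the inequality extends by density to all bounded non-negative $\chi\in W^{1,2}(X)$ vanishing outside a set $\Subset B$.

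\smallskip

The heat flow $P_t$ is given by a symmetric kernel of probability measures $p_t(x,\cdot)\ll\meas$. Set $I(t):=\int_0^te^{2Ks}\di s\ge t(1-K^-t)$. We use the following known facts.
\begin{itemize}
\item[(H1)] For $g\in L^2(X)$ one has $2I(t)|\nabla P_tg|^2\le P_t(g^2)-(P_tg)^2$. For bounded $g$, the function $P_tg$ is Lipschitz with constant $(2I(t))^{-1/2}\|g\|_\infty$. A function in $W^{1,2}(X)$ with $|\nabla g|\le L$ has an $L$-Lipschitz representative. See \cite{AGS14,AGS15}.
\item[(H2)] Wang's Harnack inequality \cite{Wang,Li}: for $a>1$ and $x,y\in X$,
\[
|P_tg(x)|^a\le P_t(|g|^a)(y)\exp\Big(\frac{a\,\dist^2(x,y)}{4(a-1)I(t)}\Big).
\]
\item[(H3)] The Davies--Gaffney estimate \cite{Davies}: $\|\one_AP_t(\one_{A'}g)\|_2\le e^{-\dist^2(A,A')/4t}\|g\|_2$. Its proof, by differentiating an exponentially weighted $L^2$ norm, uses no compactness.
\item[(H4)] There are linear operators $\mathsf H_t$ on $L^2(TX)$ such that $\mathsf H_t\nabla g=\nabla P_tg$ for $g\in W^{1,2}(X)$ and $|\mathsf H_tV|\le e^{-Kt}P_t|V|$ a.e. See \cite{Gigli18,Braun}.
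\end{itemize}
Let $1<\ell\le2$, $0\le w\in L^\ell(X)$ and $z_s:=(P_sw)^{\ell/2}$. For every bounded Lipschitz $\chi\ge0$,
\begin{equation}\label{eq:dissip}
\int\chi\,(z_0^2-z_t^2)\ge\int_0^t\!\!\int\Big(\frac{4(\ell-1)}{\ell}\chi|\nabla z_s|^2+2z_s\nabla\chi\cdot\nabla z_s\Big)\di s .
\end{equation}
For $w\in L^1\cap L^\infty$ this is the identity obtained by differentiating $\int\chi(P_sw)^\ell$. The choice $\chi=1$ bounds $\nabla z_s$ in $L^2((0,t)\times X)$, so the general case follows by approximation and weak lower semicontinuity.

\smallskip

We identify $L^2(TX)$ with the square integrable sections of a measurable family of closed subspaces $H_x\subset\ell^2$ \cite{Gigli18}. Fix a countable $\mathbb Q$-vector space $\mathcal G$, dense in $W^{1,2}(X)$, of bounded Lipschitz functions $g$ with $\Delta g\in L^\infty\cap W^{1,2}$. Then $\{\nabla g(x):g\in\mathcal G\}$ is dense in $H_x$ for a.e.\ $x$.

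Each $\nabla g$ with $g\in\mathcal G$ has a regular Lagrangian flow $(F_\tau)_{\tau\in[0,1]}$ \cite{AT,Gigli18}. Its trajectories are uniformly Lipschitz, $F_0$ is the identity and $(F_\tau)_\sharp\meas\le C\meas$. For $w\in W^{1,2}(X)$ and a.e.\ $x$, the function $\tau\mapsto w(F_\tau(x))$ is in $W^{1,1}(0,1)$, with derivative $(\nabla w\cdot\nabla g)(F_\tau(x))$. Since $w\circ F_\tau\to w$ in $L^1$ as $\tau\to0$ for every $w\in L^1$, a property that holds at $F_\tau(x)$ for a.e.\ $(x,\tau)$ holds $\meas$-a.e.

The next lemma compensates for the lack of local compactness.

\begin{lemma}\label{lem:compact}
Let $B$ be open and bounded and let $2\le q<\infty$. There are $\omega_n\in W^{1,2}(B)$, with values in $[0,1]$ and each vanishing outside a compact subset of $X$, such that $\omega_n\to1$ and $|\nabla\omega_n|\to0$ in $L^q(B)$.
\end{lemma}

\begin{proof}
Let $(x_i)$ be dense in $X$ and put
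\[
\eta_j:=\min\big\{1,\big(2-2^j\dist(\cdot,\{x_1,\dots,x_{i_j}\})\big)_+\big\},
\]
with $i_j$ so large that $2^{jq}\meas(B\cap\{\eta_j<1\})\le2^{-j}/n$. Then $\omega_n:=\inf_{j\ge1}\eta_j$ vanishes outside a closed totally bounded set. Since $|\nabla\omega_n|\le\sup_j|\nabla\eta_j|$, both $\meas(B\cap\{\omega_n<1\})$ and $\int_B|\nabla\omega_n|^q$ are at most $1/n$.
\end{proof}

Suppose that each point of $B$ has a neighbourhood where $w\in W^{1,2}$ and $\Delta w\ge g$. By a finite partition of unity, the inequality can be tested with any bounded non-negative Sobolev function vanishing outside a compact subset of $B$. If $g\in L^1(B)$ and $|\nabla w|\in L^r(B)$ for some $r>1$, testing with $\chi\omega_n$ shows that $\Delta w\ge g$ in $B$. We refer to this as \emph{locality}.

\subsection{Energy and harmonic maps}\label{sub:energy}

A family $(\xi_i)$ in a Hilbert space is \emph{Bessel} if $\sum_i(\xi_i\cdot\xi)^2\le|\xi|^2$ for all $\xi$, and \emph{Parseval} if equality always holds. Equivalently, it is Bessel if $|\sum b_i\xi_i|^2\le\sum b_i^2$ for all scalars $b_i$. A Bessel family extends to a Parseval one: add the images of an orthonormal basis under $(\mathrm{Id}-\sum\xi_i\otimes\xi_i)^{1/2}$.

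\begin{definition}\label{def:energy}
Let $Y$ be a complete metric space and $B\subset X$ open and bounded. Let $u:B\to Y$ be a Borel map, let $(Q_j)$ be dense in its range, and assume that $\dist_Y(u,Q_j)\in W^{1,2}(B)$ for all $j$. For $\xi\in H_x$ set
\begin{gather*}
|\di u(\xi)|:=\sup_j|\nabla\dist_Y(u,Q_j)(x)\cdot\xi|,\qquad|\di u|_\op(x):=\sup_{|\xi|\le1}|\di u(\xi)|,\\
|\di u|^2(x):=\sup\Big\{\sum_i|\di u(\xi_i)|^2:\ (\xi_i)\text{ a Bessel family in }H_x\Big\}.
\end{gather*}
We write $u\in W^{1,2}(B;Y)$ if $|\di u|\in L^2(B)$. Such a map is \emph{minimizing in $B$} if $\int_B|\di u|^2\le\int_B|\di w|^2$ for every $w\in W^{1,2}(B;Y)$ that agrees with $u$ outside a set $\Subset B$. A map is \emph{harmonic} on $\Omega$ if it is minimizing in some ball around each point of $\Omega$.
\end{definition}

The last supremum can be taken over the projections of countably many finite Bessel families of $\ell^2$, so $|\di u|$ is measurable. For $\CAT(\kappa)$ targets the seminorm $|\di u(\cdot)|$ is Hilbertian \cite{GTa,DGPS}, and $|\di u|$ is its Hilbert--Schmidt norm. On an $\RCD(K,N)$ space of essential dimension $n$, the seminorm is the metric differential and $|\di u|^2$ is $n+2$ times the Korevaar--Schoen energy density \cite[Theorem 3.13 and Proposition 6.7]{GTb}. Hence the harmonic maps of \cite{MS,Gigli23,Gen} are harmonic in our sense. These identifications are not used in the proofs.

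The following observation is essentially contained in \cite{GTa}.

\begin{lemma}\label{lem:flow}
Let $u$ be as in Definition \ref{def:energy}, with $|\di u|_\op\in L^2(B)$, and let $F_\tau$ be the flow of $\nabla g$, $g\in\mathcal G$. For a.e.\ $x$, on every compact time interval during which $F_\tau(x)\in B$, the curve $u(F_\tau(x))$ agrees a.e.\ with an absolutely continuous curve of metric speed $|\di u(\nabla g)|(F_\tau(x))$.
\end{lemma}

\begin{proof}
For a.e.\ $x$, all the functions $\dist_Y(u(F_\tau(x)),Q_j)$ are Sobolev in $\tau$, and the supremum of the moduli of their derivatives is the integrable function $|\di u(\nabla g)|(F_\tau(x))$. So the curve has an absolutely continuous representative. The speed of such a curve is exactly this supremum.
\end{proof}

Thus an inequality between the increments of Sobolev maps and functions can be differentiated along the flows. The resulting inequality holds a.e.\ for $\xi=\nabla g$, and by density for all $\xi\in H_x$. We call this \emph{differentiating} the inequality.

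For instance, let $w$ be a Lipschitz function of $u_1,\dots,u_k\in W^{1,2}$, with values in a metric space. Each $\dist(w,Q)$ is a countable infimum of functions $\mathrm{const}+C\sum_i\dist(u_i,Q^i)$, hence is Sobolev. Differentiating gives $|\di w(\xi)|\le C\sum_i|\di u_i(\xi)|$, so $w\in W^{1,2}$. In the same way, $|\nabla(\varphi\circ u)\cdot\xi|\le|\di u(\xi)|$ for every $1$-Lipschitz $\varphi:Y\to\R$, so Definition \ref{def:energy} does not depend on $(Q_j)$. Also, $|\di u|=|\di w|$ a.e.\ on $\{u=w\}$.

Summing over Parseval families shows that, for $a_i\ge0$ and a quadratic form $\mathsf q$ of finite rank,
\begin{equation}\label{eq:trace}
|\di w(\xi)|^2\le\sum_ia_i|\di u_i(\xi)|^2+\mathsf q(\xi)\quad\forall\xi\qquad\Longrightarrow\qquad|\di w|^2\le\sum_ia_i|\di u_i|^2+\tr\mathsf q .
\end{equation}

The next result is not needed later. It shows that the argument of \cite{KS} still produces harmonic maps.

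\begin{proposition}\label{prop:exist}
Let $Y$ be a complete $\CAT(0)$ space, let $\Omega$ be open and bounded with $\meas(X\setminus\Omega)>0$, and let $\bar u\in W^{1,2}(\Omega;Y)$. The energy has a unique minimizer among the maps $u\in W^{1,2}(\Omega;Y)$ with $\dist_Y(u,\bar u)\in W^{1,2}_0(\Omega)$, and this minimizer is harmonic.
\end{proposition}

\begin{proof}
By (H2), $P_1\one_{X\setminus\Omega}\ge c>0$ on $\Omega$. Hence every $g\in W^{1,2}_0(\Omega)$ satisfies $\int gP_1g\le\int g^2P_1\one_\Omega\le(1-c)\int g^2$, and so $c\int g^2\le\int g(g-P_1g)\le\int|\nabla g|^2$.

The pointwise midpoint $w$ of two competitors $u,v$ is a competitor. Differentiating the midpoint inequality of \cite[Section 2.2]{KS} and using \eqref{eq:trace} gives
\[
|\di w|^2+\tfrac14|\nabla\dist_Y(u,v)|^2\le\tfrac12|\di u|^2+\tfrac12|\di v|^2 .
\]
So minimizing sequences are Cauchy in $L^2(\Omega;Y)$, and the minimizer is unique. The energy is lower semicontinuous, being the supremum of the functionals $\int\sum_i(\nabla\dist_Y(u,Q_i)\cdot V_i)^2$ over finitely many points $Q_i$ and pointwise Bessel vector fields $V_i$.
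\end{proof}

\subsection{The cone over the target}\label{sub:cone}

Suppose that a harmonic map takes values in a ball $\overline B_D(o)$ of a $\CAT(\kappa)$ space, with $\sqrt\kappa D\le\rho<\pi/2$. This ball is convex, and it becomes $\CAT(1)$ when the distance is multiplied by $\rho/D$. Replacing the target by the closed convex hull of $o$ and the range, we can assume that
\begin{equation}\label{eq:Y}
Y\text{ is a complete separable $\CAT(1)$ space},\qquad Y=\overline B_\rho(o),\quad\rho<\pi/2 .
\end{equation}

The Euclidean cone $(\mathcal C,\dist_{\mathcal C})$ over $Y$ is a complete $\CAT(0)$ space \cite[II.3.14]{BH}. We identify $Y$ with its unit sphere and set $\ip{aQ}{bQ'}:=ab\cos\dist_Y(Q,Q')$, so that
\[
\dist_{\mathcal C}^2(Z,W)=|Z|^2+|W|^2-2\ip ZW .
\]
On $Y$ the distances $\dist_{\mathcal C}\le\dist_Y\le\frac\pi2\dist_{\mathcal C}$ give the same metric speeds. For $Z,W\ne0$,
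\begin{equation}\label{eq:normalize}
|Z||W|\,\dist^2_{\mathcal C}\big(Z/|Z|,W/|W|\big)\le\dist_{\mathcal C}^2(Z,W).
\end{equation}
Reshetnyak's quadruple comparison \cite[Proposition 2.4]{Sturm03} reads
\begin{equation}\label{eq:quad}
\ip Z{Z'}+\ip W{W'}-\ip{Z'}W-\ip Z{W'}\le\dist_{\mathcal C}(Z,W)\,\dist_{\mathcal C}(Z',W').
\end{equation}

A boundedly supported probability measure $\nu$ on $\mathcal C$ has a barycenter $b$, which is $1$-Lipschitz in $\nu$ for the Wasserstein distance $W_1$. It satisfies
\[
\int\big(\dist_{\mathcal C}^2(Z,W)-\dist_{\mathcal C}^2(b,W)\big)\di\nu(W)\ge\dist_{\mathcal C}^2(Z,b)\qquad\forall Z\in\mathcal C;
\]
see \cite[Proposition 4.4 and Theorem 6.3]{Sturm03}. Replacing $Z$ by $\tau Z$, and taking $\tau\to\infty$ and $\tau=0$, we obtain
\begin{equation}\label{eq:Jensen}
\int\ip WZ\di\nu(W)\le\ip bZ\quad\text{for all }Z\in\mathcal C,\qquad\text{with equality for }Z=b .
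\end{equation}

The cone over a geodesic is a flat sector. So $aQ+a'Q'$ is defined for $a,a'\ge0$ and $Q,Q'\in Y$, and has its Euclidean norm. By \eqref{eq:Jensen},
\begin{equation}\label{eq:super}
\ip{aQ+a'Q'}Z\ge a\ip QZ+a'\ip{Q'}Z .
\end{equation}

Let $u,v$ be Sobolev maps into $Y$ and let $\eta$ be a Sobolev function with values in $[0,1]$. Put $W:=(1-\eta)u+\eta v$ and $w:=W/|W|$. Then $|W|^2=1-\eta(1-\eta)\dist^2_{\mathcal C}(u,v)\ge\cos^2\rho$. Convexity of $\dist_{\mathcal C}$ gives
\[
\dist_{\mathcal C}(W_x,W_y)\le(1-\eta_x)\dist_{\mathcal C}(u_x,u_y)+\eta_x\dist_{\mathcal C}(v_x,v_y)+|\eta_x-\eta_y|\,\dist_{\mathcal C}(u_y,v_y),
\]
where subscripts denote evaluation. By differentiation, \eqref{eq:normalize} and Minkowski's inequality,
\begin{equation}\label{eq:interp}
|W|\,|\di w|\le(1-\eta)|\di u|+\eta|\di v|+\dist_Y(u,v)|\nabla\eta| .
\end{equation}

We call $v:X\to Y$ \emph{admissible} if it is Sobolev on every ball and $\dist_Y(v,o),|\di v|\in L^2(X)$. Most of the paper is set in the following situation.
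\begin{itemize}
\item[(S)] The target satisfies \eqref{eq:Y}. The map $u:X\to Y$ is admissible, equal to $o$ outside a bounded set, and minimizing in $B=B_R(x_0)$. We write $f:=|\di u|$.
\end{itemize}
Any harmonic map into a target as in \eqref{eq:Y} agrees near a given point with a map as in (S): interpolate with the constant $o$ by means of a cut-off function. By \eqref{eq:interp}, this preserves boundedness of $|\di u|$. Until Section \ref{sec:estimate}, constants in statements made under (S) may depend on all the data in (S).

\section{Auxiliary results}

We start with two linear estimates. For vectors $V_1,\dots,V_k$ in a Hilbert space, let
\[
\mathsf N(V_1,\dots,V_k):=\sup\Big\{\Big(\sum_i(V_i\cdot\xi_i)^2\Big)^{1/2}:\ (\xi_i)_{i\le k}\text{ Bessel}\Big\}.
\]
This is a norm, and $\mathsf N(LV_1,\dots,LV_k)\le\|L\|\,\mathsf N(V_1,\dots,V_k)$ for every linear map $L$ between Hilbert spaces.

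\begin{lemma}\label{lem:vector}
For $g_1,\dots,g_k\in W^{1,2}(X)$ we have, a.e.,
\[
\mathsf N(\nabla P_tg_1,\dots,\nabla P_tg_k)\le e^{-Kt}P_t\,\mathsf N(\nabla g_1,\dots,\nabla g_k).
\]
\end{lemma}

\begin{proof}
The Gram--Schmidt process gives measurable partial isometries $E_x:\R^k\to H_x$ whose ranges contain the vectors $\nabla g_i(x)$. With $c_i:=E^*\nabla g_i$ we have $\nabla g_i=Ec_i$ and $\mathsf N((c_i)_i)=\mathsf N((\nabla g_i)_i)$. It therefore suffices to show that
\[
\mathsf N\big((\mathsf H_t(Ec_i))_i\big)\le e^{-Kt}P_t\,\mathsf N((c_i)_i)\qquad\text{for all }c_1,\dots,c_k\in L^2(X;\R^k).
\]
Approximate the $k$-tuple $(c_i)$ by simple functions. By the triangle inequality we may assume that $c_i=\one_Az_i$, with $z_i\in\R^k$ and $\meas(A)<\infty$. By (H4), for a.e.\ $x$ the linear map $z\mapsto\mathsf H_t(\one_AEz)(x)$ has norm at most $e^{-Kt}P_t\one_A(x)$. The claim follows.
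\end{proof}

The second estimate localizes the heat flow with Lipschitz cut-off functions only. Deriving off-diagonal bounds from (H2) is a known technique; see \cite{Tam}.

\begin{lemma}\label{lem:local}
For each $\theta\in(0,1)$ there are $q\ge2$, $\eps\in(0,1)$ and $\gamma,C>0$, with $q=2$ if $\theta=1/10$, such that the following holds. Let $B_R$ be a ball and $T:=\min\{R^2,\gamma/K^-\}$. Consider one of these two cases, with norms taken on $B_R$:
\begin{itemize}
\item[(a)] $\theta=1/10$, $w\in W^{1,2}(B_R)$, $\Delta w\ge g$ in $B_R$, and $M:=\|w\|_2+R\|\nabla w\|_2$;
\item[(b)] $w=z^2$ with $z\in W^{1,2}(B_R)\cap L^{2q}(B_R)$, $\Delta w\ge|\nabla z|^2+g$ in $B_R$, and $M:=\|w\|_q$.
\end{itemize}
There is a cut-off function $\zeta$ in $B_R$, equal to $1$ on $B_{\theta R}$ and depending only on $B_R$ and $\theta$, with this property. For every bounded probability density $\phi$ vanishing outside $B_{\theta R}$, the function $y(s):=\int\zeta^2wP_s\phi$ satisfies
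\begin{equation}\label{eq:local}
y'(s)\ge\int\zeta^2g\,P_s\phi-E(s),\qquad\int_0^tE(s)\di s\le CM\,\meas(B_{\eps R})^{-1/q}e^{-\gamma R^2/t},
\end{equation}
for some $E\ge0$ and all $s,t\in(0,T]$.

In particular, if $\theta=1/10$, $w\ge0$ and $g=-\alpha w$ with $\alpha\ge0$ constant, then $w\le C'M$ a.e.\ on $B_{R/10}$, where $C'$ depends only on $\alpha$, $K$ and the ball.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Set $\theta_j:=1-2^{-j}(1-\theta)$. Choose $1<a<q\le2a$, with $q\ge2$, and $\eps<\theta_1$ such that
\[
\frac{(\theta+\eps)^2}{4(a-1)}<\frac{(\theta_1-\eps)^2}2\Big(\frac1a-\frac1q\Big).
\]
For any $\theta$ we can take $q=2a$ large and $\eps$ small. For $\theta=1/10$ we take $(a,q,\eps)=(3/2,2,1/100)$.

Let $A:=X\setminus B_{\theta_1R}$ and $b:=q/(q-a)\ge2$. By (H3),
\[
\int_A(P_s\one_{B_{\eps R}})^b\le e^{-(\theta_1-\eps)^2R^2/2s}\meas(B_{\eps R}).
\]
Let $h\in L^q(X)$ vanish outside $A$ and let $x\in B_{\theta R}$. Average (H2) over $y\in B_{\eps R}$, then use the symmetry of $P_s$ and H\"older's inequality:
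\[
|P_sh(x)|\le\frac{\|h\|_q}{\meas(B_{\eps R})^{1/q}}\exp\Big(\frac{(\theta+\eps)^2R^2}{4(a-1)I(s)}-\frac{(\theta_1-\eps)^2R^2}{2s}\Big(\frac1a-\frac1q\Big)\Big).
\]
If $\gamma$ is small and $K^-s\le\gamma$, the exponent is at most $-\gamma R^2/s$. Write $\phi_s:=P_s\phi$ and $\ell:=q/(q-1)$. By duality,
\[
\|\phi_s\|_{L^\ell(A)}\le\beta:=\meas(B_{\eps R})^{-1/q}e^{-\gamma R^2/t}\qquad\text{for }s\le t\le T .
\]

\textbf{Step 2.} Let $\eta$ be a $C/R$-Lipschitz function with values in $[0,1]$, vanishing on $B_{\theta_1R}$ and equal to $1$ outside $B_{\theta_2R}$. Apply \eqref{eq:dissip} to $\phi$ with $\chi=\eta^2$. Its left-hand side is non-positive, so Young's inequality gives
\[
\int_0^t\!\!\int\eta^2|\nabla\phi_s^{\ell/2}|^2\di s\le CR^{-2}t\beta^\ell .
\]
As $|\nabla\phi_s|=\frac2\ell\phi_s^{1-\ell/2}|\nabla\phi_s^{\ell/2}|$, H\"older's inequality yields $\int_0^t\|\nabla\phi_s\|_{L^\ell(X\setminus B_{\theta_2R})}\di s\le C\beta t/R$. Let $\zeta$ be a $C/R$-Lipschitz cut-off function, equal to $1$ on $B_{\theta_2R}$ and to $0$ outside $B_{\theta_3R}$. Then
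\begin{equation}\label{eq:offdiag}
\int_0^t\big\||\nabla\zeta|\big(R^{-1}\phi_s+|\nabla\phi_s|\big)\big\|_\ell\di s\le C\beta .
\end{equation}

\textbf{Step 3.} The function $y$ is continuous, it is $C^1$ for $s>0$, and
\[
y'=-\int\nabla w\cdot\nabla(\zeta^2\phi_s)+2\int\zeta\phi_s\nabla w\cdot\nabla\zeta-2\int\zeta w\nabla\zeta\cdot\nabla\phi_s .
\]
In case (b) this follows by truncating $z$, since $\phi_s$ is Lipschitz. In case (a), \eqref{eq:local} is now a consequence of \eqref{eq:offdiag}. In case (b) we use in addition that
\[
2\zeta|\nabla w||\nabla\zeta|\le\zeta^2|\nabla z|^2+4w|\nabla\zeta|^2 .
\]

For the last assertion, \eqref{eq:local} gives $\int w\phi\le e^{\alpha T}\big(M\|\phi_T\|_2+\int_0^TE\big)$. The norm $\|\phi_T\|_2$ is bounded independently of $\phi$, by (H2) with $a=2$ and duality.
\end{proof}

We turn to maps. The next bound does not use minimality. Its sharp constant is essential.

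\begin{lemma}\label{lem:energy}
Assume (S) and let $A\subset X$ be closed and bounded. Then
\[
\limsup_{t\to0}\frac1{2t}\int_A\int\dist_Y^2(u(x),u(y))\,p_t(x,\di y)\di\meas(x)\le\int_Af^2 .
\]
\end{lemma}

\begin{proof}
Fix $r>0$, let $A_r$ be the $r$-neighbourhood of $A$ and put $M:=\|f\|_{L^2(A_r)}$. Given $\sigma>0$, choose a finite Borel partition $(A_i)$ of $A$ and points $Q_i\in Y$ such that the functions $d_i:=\dist_Y(u,Q_i)$ satisfy $\sum_i\int_{A_i}d_i^2\le\sigma^2$. Set $a_i:=P_s\one_{A_i}$ and $J(s):=\sum_i\int d_i^2a_i$. Then $J(0)\le\sigma^2$ and
\[
J'(s)=-2\sum_i\int d_i\nabla d_i\cdot\nabla a_i .
\]

By (H1), a.e.\ we have $2I(s)|\sum c_i\nabla a_i|^2\le\sum c_i^2a_i$ for all scalars $c_i$. Thus the vectors $\xi_i:=(2I(s)/a_i)^{1/2}\nabla a_i$, taken to be zero where $a_i=0$, form a Bessel family. Hence $\sum_i(\nabla d_i\cdot\xi_i)^2\le f^2$, and
\[
J'(s)\le\frac2{\sqrt{2I(s)}}\int f\Big(\sum_id_i^2a_i\Big)^{1/2}.
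\]
The integral over $A_r$ is at most $MJ^{1/2}$. The rest is at most $\pi\int_{X\setminus A_r}f\,(P_s\one_A)^{1/2}$. Since $f$ has bounded support, (H3) bounds this by $t^2$ for all $s\le t$, once $t$ is small, independently of $\sigma$. Using $MJ^{1/2}+t^2\le(M^2+t^2)^{1/2}(J+t^2)^{1/2}$ and integrating, we find
\[
J(t)^{1/2}\le\sigma+t+(M^2+t^2)^{1/2}\int_0^t\frac{\di s}{\sqrt{2I(s)}} .
\]
The last integral is $\sqrt{2t}\,(1+o(1))$. By the symmetry of $P_t$, the square root of the double integral in the statement is at most $J(t)^{1/2}+\sigma$. Let $\sigma\to0$, then $t\to0$, then $r\to0$.
\end{proof}

Under (S), minimality is used only through the next lemma. For $N<\infty$, the case $Q=o$ of (i) is \cite[Lemma 3.19]{GGZZ}.

\begin{lemma}\label{lem:var}
Assume (S).
\begin{itemize}
\item[(i)] For every $Q\in Y$ we have $\Delta\ip uQ\le-f^2\ip uQ$ in $B$.
\item[(ii)] Let $v$ be admissible and let $\eta\in W^{1,2}(X)$ take values in $[0,1]$ and vanish outside $A\Subset B$. Then
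\[
\int\eta f^2\le\int\eta|\di v|^2+C(\rho)\int_A\dist_Y(u,v)\big(f^2+|\di v|^2+|\nabla\eta|^2\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $h:=\ip uQ$ and $\eta:=\tau\chi$, where $\chi$ is a cut-off function in $B$ and $0<\tau\le1/2$. Put $W:=u+\eta Q$ and $w:=W/|W|$. We have $|W|^2=1+2\eta h+\eta^2$. Applying \eqref{eq:super} in both variables gives
\[
\dist^2_{\mathcal C}(W_x,W_y)\le\dist^2_{\mathcal C}(u_x,u_y)+2(\eta_x-\eta_y)(h_x-h_y)+(\eta_x-\eta_y)^2 .
\]
By \eqref{eq:normalize}, differentiation and \eqref{eq:trace},
\[
(1+2\eta h+\eta^2)|\di w|^2\le f^2+2\nabla\eta\cdot\nabla h+|\nabla\eta|^2 .
\]
Minimality yields $0\le2\tau\int(\nabla\chi\cdot\nabla h-\chi hf^2)+O(\tau^2)$, which proves (i).

(ii) Compare $u$ with the map $w$ in \eqref{eq:interp}. Since $|W|^{-2}\le1+C\dist_Y(u,v)$, squaring \eqref{eq:interp} gives
\[
|\di w|^2\le(1-\eta)f^2+\eta|\di v|^2+C\dist_Y(u,v)\big(f^2+|\di v|^2+|\nabla\eta|^2\big),
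\]
while $|\di w|=f$ a.e.\ outside $A$.
\end{proof}

We can now measure how far $u$ is from being its own heat kernel barycenter. Define
\begin{align*}
\mu_t(x)&:=\int\ip{u(x)}{u(y)}\,p_t(x,\di y),\\
\delta_t(x)&:=\sup_{Q\in Y}\big(P_t\ip uQ(x)-\mu_t(x)\ip{u(x)}Q\big).
\end{align*}
Then $\mu_t\le1$, and the choice $Q=u(x)$ shows that $\delta_t\ge0$.

\begin{proposition}\label{prop:defect}
Assume (S). As $t\to0$, we have $(1-\mu_t)/t\to f^2$ and $\delta_t/t\to0$ in $L^1(B_{R/20})$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:local}(a) to $w=-\ip uQ$, using Lemma \ref{lem:var}(i), and to $w=1$. As $\phi$ is arbitrary, for small $t$ we get
\[
P_t\ip uQ\le\ip uQ-\int_0^tP_s\big(\zeta^2f^2\ip uQ\big)\di s+Ce^{-\gamma R^2/t}\qquad\text{a.e.\ on }B_{R/10},
\]
with $C$ independent of $Q$. By separability and continuity in $Q$, the exceptional set can be chosen independent of $Q$. Hence, for a.e.\ $x\in B_{R/10}$,
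\begin{equation}\label{eq:meanvalue}
P_t\ip uQ(x)\le(1-a_t(x))\ip{u(x)}Q+b_t(x)\qquad\forall Q\in Y,
\end{equation}
where $a_t:=\int_0^tP_s(\zeta^2f^2)\di s$ and
\[
b_t(x):=\int_0^t\!\!\int(\zeta^2f^2)(y)\,\dist_Y(u(x),u(y))\,p_s(x,\di y)\di s+Ce^{-\gamma R^2/t}.
\]

Clearly $a_t/t\to f^2$ in $L^1(B_{R/10})$. The functions $y\mapsto\int\dist_Y(u(x),u(y))\,p_s(y,\di x)$ are uniformly bounded, and by Lemma \ref{lem:energy} they tend to $0$ in measure on $B$. By symmetry of the kernel, $b_t/t\to0$ in $L^1(B_{R/10})$.

Taking $Q=u(x)$ in \eqref{eq:meanvalue} shows that $1-\mu_t-a_t+b_t\ge0$. By Lemma \ref{lem:energy} and $1-\cos r\le r^2/2$, the integral of this function over the closed ball of radius $R/20$ is $o(t)$. So $1-\mu_t-a_t$ is $o(t)$ in $L^1(B_{R/20})$. Finally, \eqref{eq:meanvalue} gives $\delta_t\le|1-\mu_t-a_t|+b_t$.
\end{proof}

\section{The key approximation theorem}

Let $Y$ satisfy \eqref{eq:Y} and let $v:X\to Y$ be admissible. Let $\bar v(x)\in\mathcal C$ be the barycenter of $v_\sharp p_t(x,\cdot)$, and write
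\[
\bar v=\lambda\,T_tv,\qquad\lambda:=|\bar v|,\qquad T_tv:X\to Y .
\]
By \eqref{eq:Jensen}, we have $\cos\rho\le\lambda\le1$ and
\begin{equation}\label{eq:T}
P_t\ip vQ(x)\le\lambda(x)\ip{T_tv(x)}Q\quad\text{for all }Q\in Y,\qquad\text{with equality for }Q=T_tv(x).
\end{equation}

\begin{lemma}\label{lem:step}
The map $T_tv$ is Lipschitz and admissible. Almost everywhere,
\begin{gather*}
\lambda|\di T_tv|\le e^{-Kt}P_t|\di v|,\qquad\lambda|\di T_tv|_\op\le e^{-Kt}P_t|\di v|_\op,\\
2I(t)\lambda^2|\di T_tv|^2_\op\le1-\lambda^2 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $(\varphi_j)$ be dense, for pointwise convergence, among the $1$-Lipschitz functions on $\mathcal C$ vanishing at $o$. Then $\varphi_j\circ v\in W^{1,2}(X)\cap L^\infty(X)$. Put $g_j:=P_t(\varphi_j\circ v)$. The contraction property of barycenters and Kantorovich duality give
\[
\dist_{\mathcal C}(\bar v(x),\bar v(y))\le\sup_j|g_j(x)-g_j(y)|,\qquad\dist_{\mathcal C}(\bar v,o)\le P_t\dist_{\mathcal C}(v,o).
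\]
By (H1) and \eqref{eq:normalize}, $T_tv$ is Lipschitz and $\dist_Y(T_tv,o)\in L^2(X)$. Differentiating, we obtain
\[
\lambda|\di T_tv(\xi)|\le\sup_j|\nabla g_j\cdot\xi| .
\]
Therefore $\lambda|\di T_tv|$ is at most the supremum of $\mathsf N(\nabla g_{j_1},\dots,\nabla g_{j_k})$ over all finite lists of indices. Since $\mathsf N\big((\nabla(\varphi_{j_i}\circ v))_i\big)\le|\di v|$, the first inequality follows from Lemma \ref{lem:vector}. The second follows from (H4). For the third, (H1) and \eqref{eq:T} give
\[
2I(t)|\nabla g_j|^2(x)\le\int\dist^2_{\mathcal C}(v(y),\bar v(x))\,p_t(x,\di y)=1-\lambda^2(x).\qedhere
\]
\end{proof}

For $p>1$, $a\ge0$ and $1/p<b\le1$, set
\[
G_p(a,b):=a^p(b-1/p)^{1-p}.
\]
This function is convex, non-decreasing in $a$ and non-increasing in $b$. Moreover,
\begin{equation}\label{eq:ray}
G_p(a,b)\le G_p(\nu a,\nu b)\qquad\text{if }0<\nu\le1\text{ and }\nu b>1/p,
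\end{equation}
because the logarithmic derivative of the right-hand side in $\nu$ is $(\nu b-1)/(\nu(\nu b-1/p))\le0$.

\begin{theorem}\label{thm:approx}
Assume (S). There are a ball $B'\subset B_{R/20}$ centred at $x_0$ and a constant $C$ such that, for all small $s>0$, the maps $v_n:=(T_{s/n})^nu$ have the following properties.
\begin{itemize}
\item[(i)] $\Lip(v_n)\le C/\sqrt s$.
\item[(ii)] If $p>1$ and $Q\in Y$ satisfy $\inf_Y\ip\cdot Q>1/p$, then a.e.
\[
G_p\big(|\di v_n|,\ip{v_n}Q\big)\le e^{-pKs}P_s\big(G_p(f,\ip uQ)\big).
\]
\item[(iii)] $\big(\dist_Y(u,v_n)-Cs^2\big)_+\to0$ in $L^1(B')$ as $n\to\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix $n$ and put $t:=s/n$, $u_j:=(T_t)^ju$ and $c:=\frac12\cos\rho$. In the step from $u_j$ to $u_{j+1}$, we denote by $\lambda\in[2c,1]$ the factor in \eqref{eq:T}. We take $s$ so small that $I(t)\ge t/2$.

\medskip
\textbf{Step 1.} We prove (i). Let $k_j:=\ip{u_j}o-c\in[c,1]$, let $L_j$ be the essential supremum of $|\di u_j|_\op/k_j$, and let $z:=|\di u_{j+1}|_\op/k_{j+1}$. The third inequality of Lemma \ref{lem:step} gives $1-\lambda\ge2c^4tz^2$. In particular $z^{-2}\ge\alpha:=2c^5t$.

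By \eqref{eq:T},
\[
P_tk_j\le\lambda k_{j+1}-c(1-\lambda)\le\lambda k_{j+1}(1-\alpha z^2).
\]
If $L_j<\infty$, the second inequality of Lemma \ref{lem:step} gives
\[
z\le e^{K^-t}L_j(1-\alpha z^2)\le e^{K^-t}L_j(1-\alpha z^2)^{1/2}.
\]
In all cases $L_{j+1}^{-2}\ge e^{-2K^-t}L_j^{-2}+\alpha$. Hence $L_n^{-2}\ge2c^5se^{-2K^-s}$, and (i) follows from (H1).

\medskip
\textbf{Step 2.} We prove (ii). By \eqref{eq:ray}, \eqref{eq:T}, Lemma \ref{lem:step} and Jensen's inequality,
\begin{align*}
G_p\big(|\di u_{j+1}|,\ip{u_{j+1}}Q\big)&\le G_p\big(\lambda|\di u_{j+1}|,\lambda\ip{u_{j+1}}Q\big)\\
&\le e^{-pKt}G_p\big(P_t|\di u_j|,P_t\ip{u_j}Q\big)\le e^{-pKt}P_t\,G_p\big(|\di u_j|,\ip{u_j}Q\big).
\end{align*}
It remains to iterate.

\medskip
\textbf{Step 3.} For the rest of the proof let $p:=1/c\ge2$. Define
\[
D_j:=\dist_{\mathcal C}(u,u_j),\qquad H_j:=\big(\ip uo\ip{u_j}o\big)^{1/2}\in[2c,1],\qquad\Phi_j:=G_p(D_j,H_j).
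\]
We claim that, for some $C_0=C_0(\rho)$,
\begin{equation}\label{eq:Phi}
\Phi_0=0,\qquad D_j^p\le\Phi_j\le C_0,\qquad\Phi_{j+1}\le P_t\Phi_j+C_0\delta_t .
\end{equation}
Only the last inequality needs proof. Fix $x$ and evaluate all functions there. Write $\mu=\mu_t$, $\delta=\delta_t$, $D=D_{j+1}$, $H=H_{j+1}$, $\bar D=P_tD_j$ and $\bar H=P_tH_j$. Since $\Phi_{j+1}$ is bounded, we may assume that $\delta\le c^2$. Then $2c\le P_t\ip uo\le\mu\ip uo+\delta$ forces $\mu>0$, so $\nu:=(\mu+\lambda)/2\in(0,1]$.

Apply \eqref{eq:quad} with $Z=u(x)$, $W=u_{j+1}(x)$, $Z'=u(y)$ and $W'=u_j(y)$, and integrate against $p_t(x,\di y)$. By the definitions of $\mu,\delta$ and by \eqref{eq:T},
\[
(\mu+\lambda)\big(1-\ip ZW\big)-\delta\le D\bar D .
\]
This says that $\nu D^2\le D\bar D+\delta$, whence $\nu^2D^2\le\bar D^2+2\delta$. By the Cauchy--Schwarz inequality and \eqref{eq:T},
\[
\bar H^2\le P_t\ip uo\,P_t\ip{u_j}o\le\mu\lambda H^2+\delta\le\nu^2H^2+\delta .
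\]
In particular $\nu H\ge\sqrt3\,c$, so \eqref{eq:ray} applies. The function $(a,b)\mapsto G_p(\sqrt a,\sqrt b)$ is Lipschitz on $[0,6]\times[3c^2,1]$. Therefore
\[
\Phi_{j+1}\le G_p(\nu D,\nu H)\le G_p\Big(\sqrt{\bar D^2+2\delta},\sqrt{\bar H^2-\delta}\Big)\le G_p(\bar D,\bar H)+C_0\delta ,
\]
and Jensen's inequality proves \eqref{eq:Phi}.

\medskip
\textbf{Step 4.} We localize with a barrier. Let $U:=B_{R/20}$ and $\psi:=1-w$, where $w\in W^{1,2}_0(U)$ solves $w-s\Delta w=1$ in $U$. Then $0\le\psi\le1$, $\psi=1$ a.e.\ outside $U$, and $s\Delta\psi=\psi$ in $U$.

Let $\xi\ge0$ belong to $W^{1,2}(X)\cap L^1\cap L^\infty$. Testing the equation with $\xi\min\{1,w/\sigma\}$ and letting $\sigma\to0$ gives $s\int\nabla w\cdot\nabla\xi\le\int\psi\xi$. Taking $\xi=P_\tau\phi$, for bounded probability densities $\phi$, we deduce that $P_\tau\psi\le e^{\tau/s}\psi$ for all $\tau\ge0$. By induction, \eqref{eq:Phi} implies
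\begin{equation}\label{eq:sum}
\Phi_j\le C_0e^{jt/s}\psi+C_0\sum_{i<j}P_{it}(\one_U\delta_t)\qquad\text{a.e.}
\end{equation}
Indeed, outside $U$ this is the bound $\Phi_j\le C_0$, and in $U$ it follows from the recursion. For $j=n$, the sum in \eqref{eq:sum} has $L^1$ norm $n\|\delta_{s/n}\|_{L^1(U)}$. This tends to $0$ by Proposition \ref{prop:defect}.

Finally, every cut-off function $\chi$ in $U$ satisfies
\[
\int\chi^2\big(|\nabla\psi|^2+2s^{-1}\psi^2\big)\le4\int|\nabla\chi|^2\psi^2 .
\]
Iterating over finitely many nested balls gives $\|\psi\|_{W^{1,2}(B_{R/40})}\le Cs^{2p}$. Since $\Delta\psi\ge0$ in $U$, Lemma \ref{lem:local} yields $\psi\le Cs^{2p}$ on $B':=B_{R/400}$. Together with \eqref{eq:sum} and $D_n^p\le\Phi_n$, this proves (iii).
\end{proof}

We shall use (iii) in the following form, obtained by dominated convergence:
\begin{equation}\label{eq:close}
\limsup_{n\to\infty}\int_{B'}\dist_Y(u,v_n)\,g\le Cs^2\int_{B'}g\qquad\text{for every }0\le g\in L^1(B').
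\end{equation}

\section{Lipschitz continuity}

In this section we prove the first assertion of Theorem \ref{thm:main}. The next lemma turns the estimates of Theorem \ref{thm:approx} into differential inequalities. Taking $p<2$ in it produces Sobolev regularity.

\begin{lemma}\label{lem:limit}
Let $1<p<2$, $0\le z\in L^2(X)$ and $b\in L^1(B')$, where $B'$ is a ball. Suppose that, for every cut-off function $\chi$ in $B'$,
\[
\int\chi z^2\le e^{-2Ks}\int\chi\,(P_sz^p)^{2/p}+2s\int\chi b+o(s)\qquad\text{as }s\to0 .
\]
Then on every smaller concentric ball we have $z\in W^{1,2}$ and
\[
\Delta\frac{z^2}2\ge(2-p)|\nabla z|^2+Kz^2-b .
\]
\end{lemma}

\begin{proof}
Let $z_s:=(P_sz^p)^{1/p}$, which converges to $z$ in $L^2(X)$ as $s\to0$. By \eqref{eq:dissip} with $\ell=2/p$,
\[
\int_0^1\!\!\int\big((2-p)\chi|\nabla z_{s\tau}|^2+z_{s\tau}\nabla\chi\cdot\nabla z_{s\tau}\big)\di\tau\le\int\chi\,(b-Kz^2)+o(1).
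\]
Taking $\chi=\zeta^2$ and using Young's inequality, we see that $\int_0^1\int\zeta^2|\nabla z_{s\tau}|^2\di\tau$ stays bounded for every cut-off function $\zeta$ in $B'$. So $z\in W^{1,2}(B'')$ for every smaller concentric ball $B''$, and $\nabla z_{s\tau}\rightharpoonup\nabla z$ in $L^2((0,1)\times B'')$. We pass to the limit by weak lower semicontinuity.
\end{proof}

\begin{proposition}\label{prop:lip}
Let $u$ be as in Theorem \ref{thm:main}. Every point $x_0\in\Omega$ is the centre of a ball on which $u$ has a Lipschitz representative and $|\di u|\in W^{1,2}\cap L^\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first show that, for $\kappa=0$, the map $u$ is essentially bounded near $x_0$. Let $u$ be minimizing in a ball $B$ around $x_0$. Put $r:=\dist_Y(u,o)$ and $\bar r:=(r-\tau\chi)_+$, where $\tau>0$ and $\chi$ is a cut-off function in $B$. Let $w$ be the point of the segment $[o,u]$ at distance $\bar r$ from $o$. Since $\bar r\le r$, comparison with a Euclidean triangle gives
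\[
\dist_Y^2(w_x,w_y)\le\dist_Y^2(u_x,u_y)-(r_x-r_y)^2+(\bar r_x-\bar r_y)^2 .
\]
By \eqref{eq:trace} and minimality,
\[
\int_B|\nabla r|^2\le\int_B|\nabla\bar r|^2\le\int_B|\nabla r-\tau\nabla\chi|^2 .
\]
So $\Delta r\ge0$, and $r$ is bounded near $x_0$ by Lemma \ref{lem:local}. By Section \ref{sub:cone}, for every $\kappa\ge0$ we may now assume (S).

\medskip
\textbf{Step 2.} We prove continuity. By Theorem \ref{thm:approx}(i) and (iii), there is a set of full measure in $B'$ on which
\[
\dist_Y(u(x),u(y))\le2Cs^2+Cs^{-1/2}\dist(x,y)\qquad\text{for all small rational }s>0 .
\]
Hence $u$ has a uniformly continuous representative on $B'$. Restricting to a smaller ball and repeating the reduction, we may assume (S) with $o=u(x_0)$ and $\rho=1/2$.

\medskip
\textbf{Step 3.} We prove Sobolev regularity. Let $p:=4/3$ and $k(Q):=\ip Qo-3/4\ge\cos\frac12-\frac34>0$. Put $z:=f\,k(u)^{-1/4}$, so that $z^p=G_p(f,\ip uo)$. By Theorem \ref{thm:approx}(ii),
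\[
|\di v_n|^2\le e^{-2Ks}k(v_n)^{1/2}(P_sz^p)^{2/p}.
\]
The function $(P_sz^p)^{2/p}$ does not depend on $n$ and is bounded in $L^1(X)$ uniformly in $s$.

Given a cut-off function $\chi$ in $B'$, apply Lemma \ref{lem:var}(ii) with $v=v_n$ and with $\eta$ a small multiple of $\chi k(u)^{-1/2}$. Since $|\nabla\eta|\le C(1+f)$ and $(k(v_n)/k(u))^{1/2}\le1+C\dist_Y(u,v_n)$, we get
\[
\int\chi z^2\le e^{-2Ks}\int\chi(P_sz^p)^{2/p}+C\int_{B'}\dist_Y(u,v_n)\big(1+f^2+(P_sz^p)^{2/p}\big).
\]
By \eqref{eq:close}, the upper limit of the last term as $n\to\infty$ is $O(s^2)$. Lemma \ref{lem:limit}, with $b=0$, shows that near $x_0$ we have $z\in W^{1,2}$ and
\begin{equation}\label{eq:z}
\Delta z^2\ge|\nabla z|^2-2K^-z^2 .
\end{equation}

\textbf{Step 4.} We prove boundedness. Let $\xi\ge0$ be a bounded Sobolev function supported near $x_0$. Testing Lemma \ref{lem:var}(i), for $Q=o$, with $\xi^2$ gives $\cos\rho\int f^2\xi^2\le2\int f\xi|\nabla\xi|$. Hence $\int f^2\xi^2\le C\int|\nabla\xi|^2$. Taking $\xi=\chi\min\{z,M\}$ and letting $M\to\infty$, we find that $z\in L^4$ near $x_0$.

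By \eqref{eq:z} and Lemma \ref{lem:local}(b), $z$ is bounded near $x_0$. Thus $f=z\,k(u)^{1/4}$ belongs to $W^{1,2}\cap L^\infty$ there. Applying the last assertion of (H1) to the functions $\chi\,\dist_Y(u,Q)$, $Q\in Y$, shows that $u$ is Lipschitz near $x_0$.
\end{proof}

\section{Bochner inequality with Hessian-type term}

The inequality \eqref{eq:z} involves a weight that depends on $o$. To remove it, we use the fact that the maps $v_n$ do not depend on the point $Q$ in Theorem \ref{thm:approx}(ii). This allows us to choose $Q=u(x)$ at each point $x$.

\begin{proof}[Proof of Theorem \ref{thm:Bochner}]
Fix a ball $B^*$ on which $u$ is Lipschitz and $f=|\di u|\in W^{1,2}\cap L^\infty$. It suffices to prove \eqref{eq:BES} in $B^*$ for $\CAT(1)$ targets. The case $\kappa>0$ then follows by scaling, and the case $\kappa=0$ by letting $\kappa\downarrow0$. By locality, it is enough to show that, for all $p\in(1,2)$ and $\sigma>0$,
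\begin{equation}\label{eq:psigma}
\Delta\frac{f^2}2\ge(2-p)|\nabla f|^2+Kf^2-(1+\sigma)^2f^4
\end{equation}
near each $x_0\in B^*$. Indeed, \eqref{eq:psigma} then holds in $B^*$, and we let $p\downarrow1$ and $\sigma\downarrow0$. We may assume (S), with $f$ bounded on $X$, with $f\in W^{1,2}(B)$, and with $\rho$ as small as we wish in terms of $p$ and $\sigma$.

\medskip
\textbf{Step 1.} Put $a(x,y):=1-\ip{u(x)}{u(y)}\le1-\cos2\rho$. By separability and continuity in $Q$, Theorem \ref{thm:approx}(ii) holds for all $Q\in Y$ outside a single null set. Choosing $Q=u(x)$ and using $\ip{v_n(x)}Q\le1$, we obtain
\[
|\di v_n|^p(x)\le e^{-pKs}\int f^p(y)\Big(1-\frac{p\,a(x,y)}{p-1}\Big)^{1-p}p_s(x,\di y).
\]
For small $\rho$, the factor multiplying $f^p(y)$ is at most $1+p(1+\sigma)a(x,y)$. Set
\[
A_s:=P_sf^p,\qquad S_s(x):=\int f^p(y)\,a(x,y)\,p_s(x,\di y)\le(1-\cos2\rho)A_s(x).
\]
For small $\rho$, the mean value theorem gives
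\[
|\di v_n|^2\le e^{-2Ks}\big(A_s^{2/p}+2(1+\sigma)^2A_s^{2/p-1}S_s\big).
\]
The right-hand side is uniformly bounded. By Lemma \ref{lem:var}(ii) and \eqref{eq:close}, every cut-off function $\chi$ in $B'$ satisfies
\begin{equation}\label{eq:pre}
\int\chi f^2\le e^{-2Ks}\int\chi\big(A_s^{2/p}+2(1+\sigma)^2A_s^{2/p-1}S_s\big)+O(s^2).
\end{equation}

\textbf{Step 2.} We claim that
\begin{equation}\label{eq:quartic}
\limsup_{s\to0}\frac1s\int\chi A_s^{2/p-1}S_s\le\int\chi f^4 .
\end{equation}
Let $g\in W^{1,2}(X)\cap L^\infty(X)$ agree with $f^p$ on $B_{R/2}$. By (H3), replacing $f^p$ by $g$ in $S_s$ changes the integral in \eqref{eq:quartic} by $o(s)$. The symmetry of the kernel and the chain rule give
\begin{align*}
\frac1s\iint(g(y)-g(x))^4p_s(x,\di y)\di\meas(x)&=\frac8s\int g^3(g-P_sg)-\frac6s\int g^2(g^2-P_sg^2)\\
&\longrightarrow8\int\nabla g^3\cdot\nabla g-6\int|\nabla g^2|^2=0 .
\end{align*}
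For every $\tau>0$ we have $g(y)\le g(x)+\tau+\tau^{-3}(g(y)-g(x))^4$. Hence
\[
\int\chi A_s^{2/p-1}S_s\le\int\chi A_s^{2/p-1}(f^p+\tau)(1-\mu_s)+o(s).
\]
Now $A_s\to f^p$ boundedly and in measure, while $(1-\mu_s)/s\to f^2$ in $L^1(B')$ by Proposition \ref{prop:defect}. Letting $s\to0$ and then $\tau\to0$ proves \eqref{eq:quartic}.

By \eqref{eq:pre} and \eqref{eq:quartic}, Lemma \ref{lem:limit} applies with $z=f$ and $b=(1+\sigma)^2f^4$. This gives \eqref{eq:psigma}.
\end{proof}

\section{Dimension-free estimates}\label{sec:estimate}

It remains to prove \eqref{eq:main} and its consequences. Weighting $|\di u|$ by a function of $\cos\dist_Y(u,o)$ is a classical device; compare \cite{Choi,Serb}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion is Proposition \ref{prop:lip}. For \eqref{eq:main}, rescale the target as in Section \ref{sub:cone}, so that \eqref{eq:Y} holds on $B_R$. Put
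\[
f:=|\di u|,\qquad h:=\ip uo,\qquad c:=\tfrac12\cos\rho,\qquad\vartheta:=\theta^{1/3},\qquad\Lambda:=R^{-2}+K^- .
\]
In this proof $C$ depends only on $\theta$, $\rho$ and the exponents in use.

\medskip
\textbf{Step 1.} We derive an inequality of Keller--Osserman type. Testing \eqref{eq:BES} with $\chi/\sqrt{f^2+\sigma}$ and letting $\sigma\to0$ gives $\Delta f\ge Kf-f^3$ near each point. By Lemma \ref{lem:var}(i), we also have $\Delta h\le-f^2h$ near each point.

For $p\ge1+2/c$ let $F:=f^p(h-c)^{1-p}$, so that $f^p\le F\le c^{-p}f^p$. This is a convex $C^2$ function of $(f,h)$, non-decreasing in $f$ and non-increasing in $h$. The chain rule and $h/(h-c)\ge1+c$ give, near each point,
\begin{equation}\label{eq:KO}
\Delta F\ge\Big(pK-pf^2+(p-1)\frac h{h-c}f^2\Big)F\ge(pK+f^2)F\ge c^2F^{1+2/p}-pK^-F .
\end{equation}

\textbf{Step 2.} We bound the moments of $f$. Let $\chi$ be a $C/R$-Lipschitz cut-off function in $B_R$, equal to $1$ on $B_{\vartheta R}$. Put $\xi:=\chi\omega_n$, with $\omega_n$ given by Lemma \ref{lem:compact} for the exponent $2p+2$. As $\xi$ vanishes outside a compact subset of $B_R$, we can test \eqref{eq:KO} with $\xi^{2p+2}F$. This gives
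\[
\int\xi^{2p+2}\big(|\nabla F|^2+F^{2+2/p}\big)\le C\int\big(|\nabla\xi|^2+K^-\big)\xi^{2p}F^2 .
\]
By Young's inequality with exponents $p+1$ and $1+1/p$, both sides are at most $C\int_{B_R}(|\nabla\xi|^2+K^-)^{p+1}$. In particular $\xi^{p+1}F$ stays bounded in $W^{1,2}(X)$. Letting $n\to\infty$, we obtain $F\in W^{1,2}(B_{\vartheta R})$ and
\[
\int_{B_{\vartheta R}}f^{2p+2}\le C\Lambda^{p+1}\meas(B_R).
\]
Since $p$ can be arbitrarily large, H\"older's inequality gives
\begin{equation}\label{eq:moments}
\|f\|_{L^r(B_{\vartheta R})}\le C_r\,\Lambda^{1/2}\meas(B_R)^{1/r}\qquad\text{for every }1\le r<\infty .
\end{equation}

\textbf{Step 3.} We prove the pointwise bound. Fix $p:=1+2/c$ and put $w:=F^2$. By \eqref{eq:KO}, \eqref{eq:moments} and locality,
\[
\Delta w\ge2|\nabla F|^2+2c^2w^{1+1/p}-2pK^-w\qquad\text{in }B_{\vartheta R}.
\]
Apply Lemma \ref{lem:local}(b) on $B_{\vartheta R}$, with parameter $\vartheta$, and let $q,\eps,\gamma,T$ be the resulting constants. By \eqref{eq:moments}, $M\le C\Lambda^p\meas(B_R)^{1/q}$. Set
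\[
V:=\frac{\meas(B_R)}{\meas(B_{\eps\vartheta R})},\qquad t:=\min\Big\{T,\frac{\gamma\vartheta^2R^2}{1+\log V}\Big\}.
\]
Then $\Lambda\le C/t$, and $\int_0^tE\le C\Lambda^p\le Ct^{-p}$. Since $\int\zeta^2P_s\phi\le1$, Jensen's inequality and \eqref{eq:local} give
\[
y'\ge2c^2y^{1+1/p}-2pK^-y-E\qquad\text{on }(0,t].
\]

Let $\tilde y(s):=y(s)-\int_s^tE\le y(s)$. Wherever $\tilde y>(2pK^-/c^2)^p$, we have $\tilde y'\ge c^2\tilde y^{1+1/p}$. So, if $\tilde y(0)$ exceeds this threshold, the differential inequality holds on all of $(0,t]$. As $\tilde y(t)$ is finite, this forces $\tilde y(0)\le(p/(c^2t))^p$. In either case $\int w\phi=y(0)\le Ct^{-p}$.

The density $\phi$ is arbitrary and $f^{2p}\le w$. Therefore
\[
f\le\frac C{\sqrt t}\le C\Big(\frac{\sqrt{1+\log V}}R+\sqrt{K^-}\Big)\qquad\text{a.e.\ on }B_{\vartheta^2R}.
\]
Finally, let $\chi$ be a $C/R$-Lipschitz cut-off function in $B_{\vartheta^2R}$, equal to $1$ on $B_{\theta R}$. By (H1), the functions $\chi\,\dist_Y(u,Q)$, $Q\in Y$, are $C/\sqrt t$-Lipschitz. Hence so is $u$ on $B_{\theta R}$. Undoing the rescaling of the target and renaming $\eps$ gives \eqref{eq:main}.
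\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) The Bishop--Gromov inequality \cite[II, Theorem 2.3]{Sturm06} gives
\[
\log\frac{\meas(B_R)}{\meas(B_{\eps R})}\le N\log\frac1\eps+R\sqrt{NK^-}\le N\log\frac1\eps+\frac{N+K^-R^2}2 .
\]

(ii) For $K=0$, the volume of balls grows at most exponentially \cite[I, Theorem 4.24]{Sturm06}. So the logarithm in \eqref{eq:main} is $O(R)$ as $R\to\infty$, and $\Lip(u|_{B_{R/2}})\le CD/\sqrt R$ for large $R$, where $D=\sup_{B_R}\dist_Y(u,o)$. In both cases the right-hand side tends to $0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGMR} L.~Ambrosio, N.~Gigli, A.~Mondino, T.~Rajala, \emph{Riemannian Ricci curvature lower bounds in metric measure spaces with $\sigma$-finite measure}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{AGS14} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).

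\bibitem{AGS15} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).

\bibitem{AT} L.~Ambrosio, D.~Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).

\bibitem{Braun} M.~Braun, \emph{Heat flow on $1$-forms under lower Ricci bounds. Functional inequalities, spectral theory, and heat kernel}, J. Funct. Anal. 283 (2022).

\bibitem{BH} M.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Brighton} K.~Brighton, \emph{A Liouville-type theorem for smooth metric measure spaces}, J. Geom. Anal. 23 (2013).

\bibitem{Cheng} S.-Y.~Cheng, \emph{Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. 36 (1980).

\bibitem{Choi} H.~I.~Choi, \emph{On the Liouville theorem for harmonic maps}, Proc. Amer. Math. Soc. 85 (1982).

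\bibitem{Davies} E.~B.~Davies, \emph{Heat kernel bounds, conservation of probability and the Feller property}, J. Anal. Math. 58 (1992).

\bibitem{DGPS} S.~Di Marino, N.~Gigli, E.~Pasqualetto, E.~Soultanis, \emph{Infinitesimal Hilbertianity of locally $\CAT(\kappa)$-spaces}, J. Geom. Anal. 31 (2021).

\bibitem{ES} J.~Eells, J.~H.~Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964).

\bibitem{Freidin} B.~Freidin, \emph{A Bochner formula for harmonic maps into non-positively curved metric spaces}, Calc. Var. Partial Differential Equations 58 (2019).

\bibitem{Gen} L.~Gennaioli, \emph{Lipschitz continuity of harmonic maps between $\RCD(K,N)$ spaces and $\CAT(\kappa)$ spaces}, arXiv:2607.27010.

\bibitem{GGZZ} L.~Gennaioli, N.~Gigli, H.-C.~Zhang, X.-P.~Zhu, \emph{Comments on the regularity of harmonic maps between singular spaces}, arXiv preprint.

\bibitem{Gigli18} N.~Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).

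\bibitem{Gigli23} N.~Gigli, \emph{On the regularity of harmonic maps from $\RCD(K,N)$ to $\CAT(0)$ spaces and related results}, Ars Inven. Anal. (2023), Paper No.~5.

\bibitem{GTa} N.~Gigli, A.~Tyulenev, \emph{Korevaar--Schoen's directional energy and Ambrosio's regular Lagrangian flows}, Math. Z. 298 (2021).

\bibitem{GTb} N.~Gigli, A.~Tyulenev, \emph{Korevaar--Schoen's energy on strongly rectifiable spaces}, Calc. Var. Partial Differential Equations 60 (2021).

\bibitem{GS} M.~Gromov, R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem{HZZ} B.-X.~Han, H.-C.~Zhang, X.-P.~Zhu, \emph{Lipschitz regularity of harmonic map heat flows from $\RCD$ spaces into $\CAT(0)$ spaces}, arXiv:2608.03442.

\bibitem{JK} W.~J\"ager, H.~Kaul, \emph{Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems}, J. Reine Angew. Math. 343 (1983).

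\bibitem{Jost} J.~Jost, \emph{Equilibrium maps between metric spaces}, Calc. Var. Partial Differential Equations 2 (1994).

\bibitem{Kendall} W.~S.~Kendall, \emph{Convexity and the hemisphere}, J. London Math. Soc. 43 (1991).

\bibitem{KS} N.~Korevaar, R.~Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).

\bibitem{Ledoux} M.~Ledoux, \emph{A simple analytic proof of an inequality by P.~Buser}, Proc. Amer. Math. Soc. 121 (1994).

\bibitem{Li} H.~Li, \emph{Dimension-free Harnack inequalities on $\RCD(K,\infty)$ spaces}, J. Theoret. Probab. 29 (2016).

\bibitem{MS} A.~Mondino, D.~Semola, \emph{Lipschitz continuity and Bochner--Eells--Sampson inequality for harmonic maps from $\RCD(K,N)$ spaces to $\CAT(0)$ spaces}, arXiv:2202.01590.

\bibitem{Serb} T.~Serbinowski, \emph{Harmonic maps into metric spaces with curvature bounded above}, Ph.D. thesis, University of Utah, 1995.

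\bibitem{Sturm03} K.-T.~Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

\bibitem{Sturm05} K.-T.~Sturm, \emph{A semigroup approach to harmonic maps}, Potential Anal. 23 (2005).

\bibitem{Sturm06} K.-T.~Sturm, \emph{On the geometry of metric measure spaces I, II}, Acta Math. 196 (2006).

\bibitem{Tam} L.~Tamanini, \emph{From Harnack inequality to heat kernel estimates on metric measure spaces and applications}, arXiv:1907.07163.

\bibitem{Wang} F.-Y.~Wang, \emph{Logarithmic Sobolev inequalities on noncompact Riemannian manifolds}, Probab. Theory Related Fields 109 (1997).

\bibitem{Yokota} T.~Yokota, \emph{Convex functions and barycenter on $\CAT(1)$-spaces of small radii}, J. Math. Soc. Japan 68 (2016).

\bibitem{ZZZ} H.-C.~Zhang, X.~Zhong, X.-P.~Zhu, \emph{Quantitative gradient estimates for harmonic maps into singular spaces}, Sci. China Math. 62 (2019).

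\bibitem{ZZ} H.-C.~Zhang, X.-P.~Zhu, \emph{Lipschitz continuity of harmonic maps between Alexandrov spaces}, Invent. Math. 211 (2018).

\end{thebibliography}

\end{document}
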